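\documentclass[a4paper, 12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\wt}{\widetilde}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryD}{Corollary D}
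\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Finsler space forms with vanishing $S$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 53C60, 53C24; Secondary 53B40, 53C28, 32V40}
\keywords{Finsler geometry, flag curvature, $S$-curvature, maximal diameter theorem, harmonic manifolds, holomorphic discs, totally real submanifolds}

\begin{abstract}
The model spaces of Finsler comparison geometry are the complete, simply connected manifolds of constant flag curvature and vanishing $S$-curvature. We show that in every dimension $n\geq 3$, and for either sign of the curvature, they have infinite-dimensional moduli. In positive curvature this means that the metrics attaining equality in the Finsler maximal diameter and Obata theorems need not be Randers metrics, and may have no isometries besides the identity and the antipodal map. In negative curvature we obtain complete reversible examples that are neither Riemannian nor homogeneous, although each of their balls has the Hausdorff measure of a hyperbolic ball of the same radius. The metrics are built from holomorphic discs attached to a totally real cone. The main point is a formula that expresses their $S$-curvature through the Hilbert transform of the phase of that cone.
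\end{abstract}

\maketitle

\section{Introduction}

A Finsler manifold $(M,F)$ is a space form if it is complete, simply connected and of constant flag curvature $K$. In contrast to the Riemannian case, this condition does not determine the volumes of balls. These depend also on the $S$-curvature, which measures the change of the Busemann--Hausdorff volume under parallel transport along geodesics. The $S$-curvature enters Shen's volume comparison theorem \cite{ShenVol} and Ohta's weighted Ricci curvature \cite{Ohta}, and the part played in Riemannian comparison geometry by the sphere and by hyperbolic space passes to the space forms with
\[
K=\pm1 \qquad\text{and}\qquad S=0 .
\]
It is therefore a basic question how rigid these two equations are.

In positive curvature the question is raised by the work of Yin and He \cite{YinHe}. They call a Finsler metric on $S^n$ with $K=1$, $S=0$ and diameter $\pi$ a \emph{standard Finsler sphere}. They prove that a complete Finsler $n$-manifold with $\mathrm{Ric}\geq n-1$ and $S=0$ has diameter $\pi$, or has first eigenvalue $n$, precisely when it is a standard Finsler sphere, and they leave open what these spheres are. Examples are the Randers metrics obtained from the round metric by navigation along a Killing field \cite{BRS, BaoShen}. These depend on finitely many parameters, and to our knowledge no others were known for $n\geq3$. There are no others among reversible metrics \cite{KimMin, KimYim}, among projectively flat metrics \cite{CMS}, or, for $n\geq 3$, among $(\alpha,\beta)$-metrics \cite{YinHe}. We show that without such an additional hypothesis rigidity fails.

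\begin{theoremA}
For each $n\geq3$ there is a family of standard Finsler $n$-spheres parametrised by a neighbourhood of zero in the space of smooth divergence-free vector fields on $\R P^n$. Distinct members are realised on distinct totally real spheres in the quadric $\{z_0^2+\dots+z_n^2=1\}\subset\C^{n+1}$, and the following hold.
\begin{enumerate}
\item Every isometry between two members is the restriction of an element of $\Orth(n+1,\C)$.
\item The only Randers metrics in the family are round.
\item There are members, arbitrarily close to the round sphere, whose isometry group has order two.
\end{enumerate}
In particular, standard Finsler spheres have infinite-dimensional moduli.
\end{theoremA}

In negative curvature the known results point still more strongly to rigidity. Akbar-Zadeh \cite{AZ} showed that a complete metric with $K=-1$ and bounded Cartan torsion is Riemannian. Shen \cite{ShenNonpos} reached the same conclusion for complete metrics of negative flag curvature, constant $S$-curvature and bounded mean Cartan torsion. We know of no previous example of a complete non-Riemannian metric with $K=-1$ and $S=0$. Such metrics do exist, and unlike their spherical counterparts they can be reversible. We write $g_0$ for the metric of hyperbolic space $\bbH^n$.

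\begin{theoremB}
Let $n\geq3$ and $0<\delta<1$. There is a family of reversible Finsler metrics on $\bbH^n$, injectively parametrised by a neighbourhood of zero in an infinite-dimensional space of functions, with the following properties.
\begin{enumerate}
\item Each member is complete and has $K=-1$ and $S=0$. Its fundamental tensor satisfies $(1-\delta)g_0\leq g_y\leq(1+\delta)g_0$ for all $y\neq0$.
\item Every isometry between two members is an isometry of $g_0$.
\item A member with nonzero parameter is neither Riemannian nor homogeneous.
\end{enumerate}
\end{theoremB}

So the hypotheses on the torsion in \cite{AZ, ShenNonpos} cannot be dropped, even if one adds reversibility, $S=0$ and uniform convexity.

Both theorems come from one construction. We deform $\R^{n+1}\setminus\{0\}$ to a cone $\{x+i\phi(x)\}$ in $\C^{n+1}$ on which a given Euclidean or Lorentzian quadratic form stays real (Definition \ref{def:deformation}). In Section \ref{sec:discs} we attach holomorphic discs to this cone. In Section \ref{sec:finsler} we show that their boundaries trace out, on a level set $M_\phi$ of the quadratic form, the geodesics of a Finsler metric $F_\phi$ with $K=\pm1$. The holomorphic volume form restricts on $M_\phi$ to $e^{i\theta}\sigma$, where $\sigma$ is a real volume form and
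\[
\theta=\arg\det(I+i\,d\phi)
\]
is the \emph{phase} of the cone. It turns out that the phase controls the $S$-curvature.

\begin{theoremC}
Let $\phi$ be a small deformation.
\begin{enumerate}
\item If $\theta=0$, then $F_\phi$ has vanishing $S$-curvature, for either sign of $K$.
\item If $K=1$, then along every unit speed geodesic $\gamma$ the $S$-curvature of $\sigma$ is
\[
S_\sigma(\dot\gamma)=\sqrt{-\tfrac{d^2}{ds^2}}\;(\theta\circ\gamma),
\]
where the operator multiplies $e^{iks}$ by $|k|$.
\item If $K=1$ and the $S$-curvature of some volume form vanishes, then $\theta=0$.
\end{enumerate}
\end{theoremC}

Thus the equation $S=0$, which is posed on the unit tangent bundle, reduces to one scalar first-order equation on the base. In Section \ref{sec:realisation} we solve it and deduce Theorems A and B. We do not prove that every space form with $S=0$ arises from such a cone, so we do not obtain a classification.

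Holomorphic discs with boundary on a deformed real projective space were introduced into the study of Zoll surfaces by LeBrun and Mason \cite{LM1, LM3}, who also treated $\R P^3\subset\C P^3$ in \cite{LM2}. Bryant \cite{Bryant} constructed Finsler metrics with $K=1$ on $S^2$ from Zoll metrics, and projectively flat ones in all dimensions from complex quadrics. Lange and Mettler \cite{LangeMettler} observed that the discs of LeBrun and Mason yield metrics with $K=1$ on $S^2$. Our construction of $F_\phi$ is a higher-dimensional version of these ideas. For $n=2$, reality of the holomorphic volume form is the condition that singles out Zoll metrics in \cite{LM1, LM3}. In general it is the special Lagrangian condition of Harvey and Lawson \cite{HL} with the Lagrangian requirement removed; see \cite{LotayPacini}.

Finally, call a Finsler manifold \emph{harmonic} if the mean curvature of its small geodesic spheres depends only on their radius; see \cite{ShahTaha} for this circle of notions and for Randers examples. All our metrics are harmonic. For the reversible ones this has a purely metric consequence.

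\begin{corollaryD}
For each $n\geq3$ there are complete, reversible, inhomogeneous harmonic Finsler metrics on $\R^n$ in which, for every $r>0$, every ball of radius $r$ has the same Hausdorff $n$-measure as a ball of radius $r$ in $\bbH^n$.
\end{corollaryD}

\tableofcontents

\section{Background on Finsler geometry and notation}

Throughout, $n\geq3$ and $\kappa=\pm1$. Manifolds are connected, and maps, including isometries, are smooth. We write $\cs,\sn$ for $\cos,\sin$ if $\kappa=1$ and for $\cosh,\sinh$ if $\kappa=-1$. The standard facts recalled here can be found in \cite{BCS, ShenLectures}.

\subsection{Geodesics and flag curvature}

A \emph{Finsler metric} on $M$ is a smooth positive function $F$ on $TM\setminus0$, positively homogeneous of degree one, whose \emph{fundamental tensor} $g_y=\frac12(F^2)_{y^iy^j}\,dx^idx^j$ is positive definite. It is \emph{reversible} if $F(-y)=F(y)$. On the unit tangent bundle $UM=\{F=1\}$ the Hilbert form $\omega=F_{y^i}dx^i$ is a contact form, and its Reeb field generates the geodesic flow.

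Along a unit speed geodesic $\gamma$ there is a covariant derivative $\nabla$ that preserves $g_{\dot\gamma}$. The variation fields of families of geodesics satisfy the Jacobi equation $\nabla^2J+RJ=0$. The metric has \emph{flag curvature} $\kappa$ if $R$ always acts as $\kappa$ on the $g_{\dot\gamma}$-orthogonal complement of $\dot\gamma$. This complement is the kernel of $F_y(\dot\gamma)$.

\subsection{Volume and $S$-curvature}

Let $\sigma=\sigma(x)\,dx$ be a volume form. Its \emph{$S$-curvature} $S_\sigma$ is the derivative of $\log\bigl(\sqrt{\det g_y}/\sigma(x)\bigr)$ along the geodesic flow. Equivalently, for a parallel frame $E_1,\dots,E_n$ along $\gamma$,
\begin{equation}\label{eq:S}
S_\sigma(\dot\gamma)=-\frac{d}{ds}\log|\sigma(E_1,\dots,E_n)| .
\end{equation}
In particular $S_{e^\rho\sigma}=S_\sigma-d\rho$. The \emph{Busemann--Hausdorff volume} gives the unit ball of each tangent space the volume of the Euclidean unit ball, and $S$ without a subscript refers to this volume. The next lemma is well known.

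\begin{lemma}\label{lem:volume}
Suppose that $S_\sigma=0$.
\begin{enumerate}
\item The form $\sigma$ is a constant multiple of the Busemann--Hausdorff volume. Hence $S=0$.
\item If moreover $K=\kappa$, then $\exp_p^*\sigma=\bigl(\sn(F)/F\bigr)^{n-1}\sigma_p$ away from the origin of $T_pM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the geodesic equation as $\ddot x^i+2G^i=0$ and put $N^i_k=\partial G^i/\partial y^k$. Then $F_{x^k}=N^i_kF_{y^i}$ and $S_\sigma=N^i_i-y^i\partial_i\log\sigma$. Differentiating $S_\sigma=0$ in $y^k$ gives $\partial N^i_k/\partial y^i=\partial_k\log\sigma$. The function $m(x)=\int e^{-F}dy$ is $n!$ times the coordinate volume of the unit ball. Integration by parts gives
\[
\partial_km=\int N^i_k\,\partial_{y^i}e^{-F}\,dy=-m\,\partial_k\log\sigma .
\]
So $m\sigma$ is constant, which is the first claim.

For the second, the Jacobi fields normal to $\gamma$ that vanish at $s=0$ are $\sn(s)E(s)$ with $E$ parallel, and by \eqref{eq:S} the form $\sigma$ is constant on parallel frames.
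\end{proof}

\subsection{Boundary values of holomorphic functions}\label{subsec:hardy}

The Hilbert transform $\sfH$ acts on $2\pi$-periodic functions by $\sfH e^{ikt}=-i\operatorname{sgn}(k)e^{ikt}$. It preserves real functions and commutes with translations, and $f+i\sfH f$ has no negative Fourier modes.

Let $\mcO$ be the algebra of smooth $\pi$-periodic functions without negative modes. These are the smooth boundary values of holomorphic functions of $\zeta=e^{2it}$ in the unit disc. We call a smooth function $z(t)$ \emph{admissible} if $e^{it}z\in\mcO$. This means that $z(t+\pi)=-z(t)$ and that only modes $e^{ikt}$ with $k\geq-1$ occur. We use the same terms for vectors and matrices. The modes of a real function occur in pairs $\pm k$, so
\begin{equation}\label{eq:real}
\text{a real admissible function is a linear combination of $\cos t$ and $\sin t$.}
\end{equation}

We identify a function of $t$ that changes sign under $t\mapsto t+\pi$ with an odd function of $u=r(\cos t,\sin t)\in\R^2\setminus0$, homogeneous of degree one. Likewise, $\pi$-periodic functions are identified with even functions of degree zero. In these terms \eqref{eq:real} says that real admissible functions are linear. An admissible function $e^{-it}f(e^{2it})$ extends holomorphically, by the formula
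\[
(u_1-iu_2)\,f\Bigl(\frac{u_1+iu_2}{u_1-iu_2}\Bigr),
\]
to the $\GL^+(2,\R)$-invariant domain $\{u\in\C^2:\im(u_2/u_1)>0\}$. Hence admissibility is preserved by $\GL^+(2,\R)$. By Schwarz reflection, an admissible function that vanishes on an open subset of $\R^2$ vanishes identically.

\section{Totally real cones and holomorphic discs}\label{sec:discs}

\subsection{Deformations of the real cone}

Let $V=\R^{n+1}$, with standard basis $e_0,\dots,e_n$, Euclidean norm $|\cdot|$ and unit sphere $S^n$. Set
\[
q(x,y)=\kappa x_0y_0+x_1y_1+\dots+x_ny_n,\qquad q(x)=q(x,x),
\]
and extend $q$ complex bilinearly to $\C^{n+1}$. We also fix the convex cone
\[
\mcK=\{x\in V: x_n>0,\ x_0^2+\dots+x_{n-1}^2\leq x_n^2/4\},
\]
on which $q$ is positive.

\begin{definition}\label{def:deformation}
A \emph{deformation} is a smooth map $\phi:V\setminus0\to V$ such that
\[
\phi(\lambda x)=\lambda\phi(x)\quad(\lambda\in\R\setminus0),\qquad q(x,\phi(x))=0 .
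\]
If $\kappa=-1$ we also require that $\phi$ be supported in $\mcK\cup-\mcK$. A deformation is \emph{special} if the function $D=\det(I+i\,d\phi)$ is real.
\end{definition}

We shall impose finitely many smallness conditions, each involving finitely many derivatives of $\phi$. Accordingly, \emph{small} means small in $C^{l,1/2}(S^n)$ for a fixed, sufficiently large $l$. For small $\phi$ we put
\[
\iota(x)=x+i\phi(x),\qquad Q(x)=q(\iota(x))=q(x)-q(\phi(x)),\qquad\theta=\arg D,
\]
with $|\theta|<\pi/2$. Note that $Q$ is real.

If $\kappa=1$, let $M=M_\phi$ be the level set $\{Q=1\}$, a radial graph over $S^n$. If $\kappa=-1$, let $M=\{Q=-1,\ x_0>0\}$. In that case $Q>0$ on $\pm\mcK$ and $Q=q$ elsewhere, so $M$ is the usual hyperboloid $\bbH^n$. In both cases we equip $M$ with the volume form
\begin{equation}\label{eq:sigma}
\sigma_x(\eta_1,\dots,\eta_n)=|D(x)|\det(x,\eta_1,\dots,\eta_n).
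\end{equation}
For $\kappa=-1$ this is the hyperbolic volume.

Suppose that $\kappa=1$. The form $\Omega_z=\det(z,\cdot,\dots,\cdot)$ is holomorphic of top degree on the complex quadric $\{q=1\}$, and hence closed there. Since $d\iota_x(x)=\iota(x)$, its pullback to $M$ is $e^{i\theta}\sigma$. Scaling $\phi$ to zero gives a homotopy from $\iota(M)$ to $S^n$ inside the quadric. Therefore
\begin{equation}\label{eq:stokes}
\int_Me^{i\theta}\sigma=\int_{S^n}D\,Q^{-(n+1)/2}\,d\!\vol=\vol(S^n).
\end{equation}

\subsection{The discs}

Let $\Sigma$ be the compact manifold of Euclidean orthonormal pairs $(a,b)$ in $V$. The discs are found by solving a version of Bishop's equation \cite{Bishop}.

\begin{lemma}\label{lem:discs}
Let $\phi$ be small. There are curves $x=x_{a,b}:\R\to V\setminus0$, depending smoothly on $(t,a,b)\in\R\times\Sigma$, with the following properties.
\begin{enumerate}
\item The curve $z=\iota\circ x$ is admissible, and its coefficient of $e^{-it}$ is $w=\frac12(a+ib)$.
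\item The family is invariant under translations of $t$.
\item As $\phi\to0$ in $C^\infty$, $x_{a,b}(t)$ tends to $a\cos t+b\sin t$ uniformly with all derivatives in $(t,a,b)$. The two curves are equal if $\phi$ vanishes on the span of $a$ and $b$.
\item For linearly independent $p,y\in V$ there is exactly one $(a,b)\in\Sigma$ with $x(0)\in\R_+p$ and $x'(0)\in\R p+\R_+y$. It depends smoothly on $(p,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c(t)=a\cos t+b\sin t$. We look for $x=c+\xi$ with
\begin{equation}\label{eq:bishop}
\xi=-\sfH\bigl(\phi\circ(c+\xi)\bigr)
\end{equation}
in the Sobolev space $W^{1,2}$ of $V$-valued functions with $\xi(t+\pi)=-\xi(t)$. Fix a closed ball about zero in this space on which $\sup|\xi|\leq\frac12$. On the product of this ball with $\Sigma$ the right-hand side of \eqref{eq:bishop} is a smooth map. It tends uniformly to zero with $\phi$, and so does each of its derivatives. For small $\phi$ it is therefore a contraction of the ball. The unique fixed point depends smoothly on $(a,b)$ and tends to zero with all its derivatives in $(a,b)$.

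By uniqueness,
\[
x_{a,b}(t+t_0)=x_{c(t_0),\,c'(t_0)}(t).
\]
This is (2). Setting $t=0$ shows that $x_{a,b}(t_0)$ is jointly smooth and gives the convergence in (3). If $\phi\circ c=0$, then $\xi=0$ is the fixed point. Next,
\[
z=c+i\bigl(\phi\circ x+i\sfH(\phi\circ x)\bigr),
\]
and the second term has only positive odd modes. This proves (1). Finally, applying the Gram--Schmidt process to $(x(0),x'(0))$ defines a map $\Sigma\to\Sigma$. It is $C^1$-close to the identity, hence a diffeomorphism, and this is (4).
\end{proof}

\subsection{A holomorphic frame}

We now trivialise the tangent spaces of the cone along each disc, as is usual in the study of Riemann--Hilbert problems (cf.\ \cite{Globevnik}). In this trivialisation all the relevant objects become linear. We regard $x=x_{a,b}$ as a function of $u\in\R^2\setminus0$, as in Section \ref{subsec:hardy}.

\begin{proposition}\label{prop:frame}
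Let $\phi$ be small and $x=x_{a,b}$. There are a smooth $\pi$-periodic function $P$ with values in $\GL(V)$, an injective linear map $A:\R^2\to V$ and a bilinear form $\beta:\R^2\times V\to\R$ with the following properties.
\begin{enumerate}
\item For $B=d\iota_x\circ P$, the functions $B$, $B^{-1}$ and $\log\det B$ lie in $\mcO$, and $\im\log\det B=\theta\circ x$.
\item If $\xi$ is $V$-valued and $d\iota_x(\xi)$ is admissible, then $P^{-1}\xi$ is linear in $u$.
\item $x(u)=P(u)Au$ and $dx_u=P(u)A$.
\item $dQ_{x(u)}(P(u)\nu)=2\beta(u,\nu)$ for all $\nu\in V$. The form $h(u,v)=\beta(u,Av)$ is symmetric, and $Q(x(u))=h(u,u)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The real matrix $\Phi(t)=d\phi_{x(t)}$ is small and $\pi$-periodic. So the linear equation $P=I-\sfH(\Phi P)$ has a unique $\pi$-periodic solution in $W^{1,2}$, which is real and uniformly close to $I$. It is smooth by the translation argument of Lemma \ref{lem:discs}. Then
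\[
B=P+i\Phi P=I+i\bigl(\Phi P+i\sfH(\Phi P)\bigr)
\]
lies in $\mcO$ and is uniformly close to $I$. Expanding in powers of $B-I$ shows that $B^{-1}$ and $\log\det B$ lie in $\mcO$. Since $\det B=(D\circ x)\det P$ and $\det P>0$, we obtain (1).

In (2), the function $P^{-1}\xi=B^{-1}d\iota_x(\xi)$ is real and admissible, so \eqref{eq:real} applies.

The functions $d\iota_x(x)=z$ and $d\iota_x(x')=z'$ are admissible. By (2) we have $x=PAu$ and $x'=PA_1u$ with $A$ and $A_1$ linear, where $u=(\cos t,\sin t)$. Let $B_0$ be the mean value of $B$, which is invertible. The coefficients of $e^{-it}$ in $z=BAu$ and $z'=BA_1u$ are
\[
w=\tfrac12B_0A(1,i),\qquad -iw=\tfrac12B_0A_1(1,i).
\]
Hence $A_1(1,i)=A(-i,1)$, that is, $A_1u=Au'$. So $dx_u$ and $P(u)A$ agree on $u$ and on $u'$, which proves (3). The map $A$ is injective because $x$ and $x'$ are independent.

For $\nu\in V$ the function $\frac12dQ_x(P\nu)=q(z,B\nu)$ is real and admissible, hence linear in $u$. This defines $\beta$. By (3), the differential of $Q\circ x$ at $u$ is $2h(u,\cdot)$. So $2h$ is the Hessian of $Q\circ x$, and the rest of (4) follows from homogeneity.
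\end{proof}

Suppose that the cone $x(\R^2\setminus0)$ meets $M$. If $\kappa=1$, then $h$ is positive definite. If $\kappa=-1$, then $h$ takes negative values. It also takes positive values, since the odd map $x$ meets the hyperplane $\{x_0=0\}$, where $Q>0$. In both cases $h$ is nondegenerate, and therefore
\begin{equation}\label{eq:split}
V=A\R^2\oplus N,\qquad N=\{\nu\in V:\beta(\cdot,\nu)=0\}.
\end{equation}

\section{The induced Finsler geometry}\label{sec:finsler}

\subsection{The metric}

Let $p,y\in V$ be linearly independent, and let $x$ be the curve given by Lemma \ref{lem:discs}(4). There are unique $u\in\R_+(1,0)$ and $v\in\R^2$ with
\[
p=x(u),\qquad y=dx_u(v),
\]
and they satisfy $\det(u,v)>0$. We define
\[
L(p,y)=h(v,v).
\]
This function is smooth. It is positively homogeneous of degree $0$ in $p$ and of degree $2$ in $y$. As $\phi\to0$ it tends to $q(y)$, with all derivatives, on compact sets of independent pairs. Replacing $y$ by $y+\lambda p$ replaces $v$ by $v+\lambda u$, so
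\begin{equation}\label{eq:shift}
L(p,y+\lambda p)=L(p,y)+\lambda\,dQ_p(y)+\lambda^2Q(p).
\end{equation}
If $p\in M$ and $y\in T_pM\setminus0$, then $h(u,u)=\kappa$ and $h(u,v)=0$. Hence $L(p,y)>0$, and we may set
\[
F(p,y)=F_\phi(p,y)=\sqrt{L(p,y)} .
\]

\begin{proposition}\label{prop:convex}
For small $\phi$ the function $F$ is a complete Finsler metric on $M$. If $\kappa=-1$ and $\delta>0$ is given, then $(1-\delta)g_0\leq g_y\leq(1+\delta)g_0$ for sufficiently small $\phi$.
\end{proposition}

\begin{proof}
For $\kappa=1$ the claim follows from the compactness of $M$ and the convergence $L\to q$.

Let $\kappa=-1$ and put $\Lambda(p,y)=L(p,y)-q(y)$. Since $Q=q$ near $\bbH^n$, equation \eqref{eq:shift} shows that for $p\in\bbH^n$ the value $\Lambda(p,y)$ depends on $y$ only through its component $y^\perp$ Euclidean orthogonal to $p$. By homogeneity, the Hessian $\Lambda_{yy}$ at $(p,y)$ equals the Hessian at $(p/|p|,y^\perp/|y^\perp|)$, which is a point of $\Sigma$. As $\Sigma$ is compact, for sufficiently small $\phi$ we get
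\[
|\Lambda_{yy}(\eta,\eta)|\leq2\delta\,|\eta^\perp|^2
\]
for all $p\in\bbH^n$, all $y\notin\R p$ and all $\eta\in V$.

Write $p=\cosh r\,e_0+\sinh r\,e$ with $e$ a unit vector orthogonal to $e_0$. A vector $\eta\in T_p\bbH^n$ has the form $\lambda(\sinh r\,e_0+\cosh r\,e)+\eta_1$ with $\eta_1$ orthogonal to $e_0$ and $e$. Then
\[
|\eta^\perp|^2=\lambda^2/|p|^2+|\eta_1|^2\leq\lambda^2+|\eta_1|^2=g_0(\eta,\eta).
\]
Since $g_y=g_0+\frac12\Lambda_{yy}$, this gives the stated bounds. For $\delta<1$ they imply strong convexity, as well as forward and backward completeness.
\end{proof}

\subsection{Geodesics and flag curvature}

For $(p,y)\in UM$, with $x$, $u$ and $v$ as above, put
\begin{equation}\label{eq:geodesic}
\gamma(s)=x(u(s)),\qquad u(s)=\cs(s)\,u+\sn(s)\,v .
\end{equation}
For all $s$ we have $h(u(s),u(s))=\kappa$, $h(u(s),\dot u(s))=0$ and $h(\dot u(s),\dot u(s))=1$. So $\gamma$ is a curve in $M$ with initial velocity $y$. By Lemma \ref{lem:discs}(2) and (4), the curve $x$ attached to $\dot\gamma(s_0)$ is the original one composed with a rotation of $\R^2$. Thus $\gamma$ has unit speed, and \eqref{eq:geodesic} assigns the curve $s\mapsto\gamma(s_0+s)$ to $\dot\gamma(s_0)$. In other words, the curves \eqref{eq:geodesic} define a flow on $UM$. We denote its generator by $X$.

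For $\nu\in N$ put $E_\nu(s)=P(u(s))\nu$. These fields are tangent to $M$ by Proposition \ref{prop:frame}(4). By \eqref{eq:split} they span a complement to $\dot\gamma=PA\dot u$.

\begin{proposition}\label{prop:curvature}
The curves \eqref{eq:geodesic} are the unit speed geodesics of $F$. The fields $E_\nu$ are parallel, and $F$ has flag curvature $\kappa$.
\end{proposition}

\begin{proof}
\emph{Step 1: The variation fields.} A tangent vector to $UM$ gives a variation $\gamma_\epsilon(s)=x_\epsilon(u_\epsilon(s))$, and it is determined by the variation field $J$. All the curves $\iota\circ x_\epsilon$ are admissible, so Proposition \ref{prop:frame}(2) applies to $\partial_\epsilon x_\epsilon$. Also $\ddot u_\epsilon=-\kappa u_\epsilon$. Together with Proposition \ref{prop:frame}(3) this shows that
\[
J(s)=P(u(s))\,j(s),\qquad\text{where }\ \tfrac{d^2}{ds^2}j=-\kappa j .
\]
Decompose $j=Ak+\nu$ according to \eqref{eq:split}. As $J$ is tangent to $M$, we have $h(u(s),k(s))=0$, so $k=c(s)\dot u$. The equation $\ddot k=-\kappa k$ now reads $\ddot c\,\dot u-2\kappa\dot c\,u=0$, which forces $c$ to be constant. Hence
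\begin{equation}\label{eq:jacobi}
J(s)=c\,\dot\gamma(s)+P(u(s))\,\nu(s),\qquad \nu(s)\in N,\quad\ddot\nu=-\kappa\nu .
\end{equation}
The fields \eqref{eq:jacobi} form a space of dimension $2n-1=\dim UM$. So all of them occur.

\emph{Step 2: The curves are geodesics.} Fix $s_0$ and $\nu\in N$. The variation field $\sn(s-s_0)E_\nu(s)$ vanishes at $s_0$. At $\dot\gamma(s_0)$ it therefore corresponds to a vertical tangent vector of $UM$, namely $E_\nu(s_0)$. So $E_\nu$ is tangent to the unit sphere of $F$, that is, $F_y(\dot\gamma)E_\nu=0$.

It follows that on the field \eqref{eq:jacobi} the Hilbert form takes the value $F_y(\dot\gamma)J=c$, independently of $s$. Thus $\mathcal L_X\omega=0$. Since $\omega(X)=1$, Cartan's formula gives $d\omega(X,\cdot)=0$, and $X$ is the Reeb field.

\emph{Step 3: The curvature.} We now know that $fE_\nu$ is a Jacobi field whenever $\ddot f=-\kappa f$. The Jacobi equation becomes
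\[
2\dot f\,\nabla E_\nu+f\,\bigl(\nabla^2E_\nu+RE_\nu-\kappa E_\nu\bigr)=0 .
\]
At any given time the values of $f$ and $\dot f$ are arbitrary. Hence $\nabla E_\nu=0$ and $RE_\nu=\kappa E_\nu$. By Step 2 the $E_\nu$ span the kernel of $F_y(\dot\gamma)$, so $K=\kappa$.
\end{proof}

If $\kappa=1$ the parametrisation simplifies. The coefficient of $e^{-2it}$ in the real quadratic form $Q(x(t))=q(z(t))$ is $q(w)=0$. So $Q\circ x$ is a constant $r^2$ on the unit circle, and
\begin{equation}\label{eq:spheregeodesic}
\gamma(s)=x(s)/r .
\end{equation}
In particular, $\iota\circ\gamma$ is admissible as a function of arc length.

\subsection{Functions holomorphic along geodesics}

The following lemma recovers the embedding $\iota$ from the metric. It will be used both for Theorem C and to determine the isometries.

\begin{lemma}\label{lem:liouville}
Let $\kappa=1$ and let $f:M\to\C$ be smooth. Suppose that along every unit speed geodesic only modes $e^{iks}$ with $k\geq-1$ occur in $f$. Then $f=\ell\circ\iota+c$ for a complex linear form $\ell$ and a constant $c$. If only modes with $k\geq0$ occur, then $f$ is constant.
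\end{lemma}

\begin{proof}
Let $\mcC=\{w\in\C^{n+1}\setminus0:q(w)=0\}$. For $y\in UM$ with geodesic $\gamma$, let $W(y)$ be the coefficient of $e^{-is}$ in $\iota\circ\gamma$. By \eqref{eq:spheregeodesic} we have $W(y)=(a+ib)/2r$. So $(\lambda,y)\mapsto\lambda W(y)$ is a diffeomorphism $\R_+\times UM\to\mcC$.

Let $m$ be any integer, and suppose that only modes $k\geq-m$ occur in $f$ along geodesics. Let $f_m(y)$ be the coefficient of $e^{-ims}$ in $f\circ\gamma$, and define a function on $\mcC$ by
\[
\hat f(\lambda W(y))=\lambda^mf_m(y).
\]
The geodesic flow multiplies $W$ by $e^{-is}$ and $f_m$ by $e^{-ims}$. Hence $\hat f$ is homogeneous of degree $m$ under $\C^*$. We claim that it is holomorphic.

For $\alpha\in N\otimes\C$ consider the tangent vector to $UM$ with variation field
\[
J=P\,(\alpha e^{-is}+\bar\alpha e^{is}).
\]
Since $d\iota(J)=B(\alpha e^{-is}+\bar\alpha e^{is})$, the corresponding variation of $W$ is $B_0\alpha$. By \eqref{eq:jacobi}, these vectors form a complex complement to $\C W$ in $T_W\mcC$. The variation of $f\circ\gamma$ is
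\[
df(P\alpha)\,e^{-is}+df(P\bar\alpha)\,e^{is},
\]
with $df$ extended complex linearly. It has only modes $\geq-m$. Applying this to $\alpha$ and to $i\alpha$ shows that $df(P\alpha)$ has only modes $\geq1-m$, for every $\alpha$. So the second term does not contribute to the coefficient of $e^{-ims}$, and $d\hat f(B_0\alpha)$ is complex linear in $\alpha$. By homogeneity $d\hat f$ is also complex linear on $\C W$. This proves the claim.

Thus $\hat f$ is a holomorphic section of the $m$th power of the hyperplane bundle over the smooth quadric in $\C P^n$. Such a section is the restriction of a linear form if $m=1$, is constant if $m=0$, and vanishes if $m<0$.

Starting from $m=1$, we subtract from $f$ a function $\ell\circ\iota$ and then a constant. By induction on $-m$, all Fourier coefficients of the remainder vanish along all geodesics, so the remainder is zero. For the last assertion, start from $m=0$.
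\end{proof}

\subsection{Proof of Theorem C}

\begin{proof}[Proof of Theorem C]
Let $\nu_2,\dots,\nu_n$ be a basis of $N$. By Proposition \ref{prop:curvature} the frame $\dot\gamma,E_{\nu_2},\dots,E_{\nu_n}$ is parallel. By \eqref{eq:sigma} and Proposition \ref{prop:frame}(3),
\[
\sigma(\dot\gamma,E_{\nu_2},\dots,E_{\nu_n})=|D|\,\det P\,\det(Au,A\dot u,\nu_2,\dots,\nu_n).
\]
The last factor is constant, because $u\wedge\dot u$ is. Moreover $|D|\det P=|\det B|$. The function $\log\det B$ lies in $\mcO$ and has imaginary part $\theta\circ x$, so its real part is $-\sfH(\theta\circ x)$ up to a constant. Let $t(s)$ be the polar angle of $u(s)$. Then \eqref{eq:S} gives
\begin{equation}\label{eq:formula}
S_\sigma(\dot\gamma(s))=\frac{d}{ds}\Bigl(\sfH(\theta\circ x)\bigl(t(s)\bigr)\Bigr).
\end{equation}
If $\theta=0$, then $S_\sigma=0$, and (1) follows from Lemma \ref{lem:volume}.

Let $\kappa=1$. Then $t=s$ by \eqref{eq:spheregeodesic}, and $\theta\circ x=\theta\circ\gamma$ since $\theta$ is homogeneous of degree zero. The operator $\frac{d}{ds}\sfH$ multiplies $e^{iks}$ by $|k|$. This proves (2).

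For (3), suppose that the $S$-curvature of $e^\rho\sigma$ vanishes, so that $S_\sigma=d\rho$. By \eqref{eq:formula}, the function $\rho\circ\gamma-\sfH(\theta\circ\gamma)$ is constant along each geodesic. Hence $\theta+i\rho$ has no negative modes along any geodesic. By Lemma \ref{lem:liouville}, $\theta$ is constant, and then \eqref{eq:stokes} forces $\theta=0$.
\end{proof}

\section{Realisation}\label{sec:realisation}

\subsection{Constructing special deformations}

We begin with explicit solutions of the equation $\im D=0$. Let $Z$ be the infinitesimal rotation with $Ze_1=e_2$, $Ze_2=-e_1$ and $Ze_j=0$ for the other $j$.

\begin{lemma}\label{lem:twist}
Let $f$ be a small, smooth, even, real function on $V\setminus0$ that is homogeneous of degree zero and satisfies $df_x(Zx)=0$. If $\kappa=-1$, suppose that $f$ is supported in $\mcK\cup-\mcK$. Then $\phi(x)=f(x)Zx$ is a special deformation.
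\end{lemma}

\begin{proof}
The map $Z$ is skew for $q$, so $\phi$ is a deformation. We have $d\phi=fZ+Zx\otimes df$, and
\[
\det(I+ifZ)=1-f^2,\qquad (I+ifZ)^{-1}Zx=\frac{Zx-ifZ^2x}{1-f^2}.
\]
The formula for the determinant of a rank one perturbation now gives
\[
D=1-f^2+i\,df(Zx)+f\,df(Z^2x),
\]
which is real.
\end{proof}

Since $n\geq3$, the rotations generated by $Z$ fix $e_n$ and preserve $\mcK$. So for either sign of $\kappa$ the functions $f$ range over a neighbourhood of zero in an infinite-dimensional space.

For $\kappa=1$ we can describe all small solutions. In this case a deformation is the same thing as a vector field on $S^n$ invariant under the antipodal map, that is, a vector field on $\R P^n$. It decomposes uniquely as $\phi=v+\grad\chi$, with $v$ divergence-free and $\chi$ of mean zero.

\begin{proposition}\label{prop:special}
Let $\kappa=1$. Near zero, the map $\phi\mapsto v$ is a bijection between special deformations and smooth divergence-free vector fields on $\R P^n$.
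\end{proposition}

\begin{proof}
Consider $\mathcal P(\phi)=Q^{-(n+1)/2}\im D$ as a function on $\R P^n$. By \eqref{eq:stokes} it has mean zero. So $\mathcal P$ is a smooth map from small $C^{l,1/2}$ vector fields to $C^{l-1,1/2}$ functions of mean zero. Its derivative at zero is $\phi\mapsto\operatorname{tr}d\phi$. This is the divergence on the sphere, because $q(x,d\phi_x(x))=q(x,\phi(x))=0$.

The derivative of $\mathcal P(v+\grad\chi)$ with respect to $\chi$ at zero is therefore the Laplacian. On functions of mean zero this is an isomorphism $C^{l+1,1/2}\to C^{l-1,1/2}$. By the implicit function theorem, each small $v$ determines a unique small $\chi$ with $\mathcal P(v+\grad\chi)=0$. This is a second-order equation for $\chi$, and it is elliptic at small solutions. By Schauder theory, $\chi$ is smooth if $v$ is.
\end{proof}

\subsection{Proof of Theorem A}

\begin{proof}[Proof of Theorem A]
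Let $\kappa=1$. We take the metrics $F_\phi$ for the special deformations of Proposition \ref{prop:special}, and we identify $M_\phi$ with the totally real sphere $\iota(M_\phi)$. This sphere determines the cone over it, and hence $\phi$.

By Proposition \ref{prop:curvature} and Theorem C we have $K=1$ and $S=0$. The geodesics \eqref{eq:spheregeodesic} are $C^1$-close to great circles. So they are simple closed curves of length $2\pi$, and they satisfy $\gamma(\pi)=-\gamma(0)$. Hence the distance from $p$ to $-p$ is $\pi$. By the Bonnet--Myers theorem the diameter is $\pi$, so we have standard Finsler spheres.

(1) Let $\psi:M_\phi\to M_{\phi'}$ be an isometry. Along each geodesic of $M_\phi$ the map $\iota'\circ\psi$ is admissible. By Lemma \ref{lem:liouville}, $\iota'\circ\psi=T\circ\iota+c$ for a complex matrix $T$ and a vector $c$. Admissible functions have mean zero, so $c=0$. The polynomial $q\circ T-q$ vanishes on $\iota(M_\phi)$, and hence on the cone over it. That cone is totally real of maximal dimension, so $q\circ T=q$.

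(2) By \cite{BRS}, a Randers metric with $K=1$ on $S^n$ arises from a round metric of curvature one by navigation along a Killing field $Y$ with $|Y|<1$. Its unit speed geodesics are the curves $s\mapsto\exp(sY)c(s)$, with $c$ a unit speed great circle \cite{Robles}. If they are all $2\pi$-periodic, then $\exp(2\pi Y)=I$. The eigenvalues of the skew matrix $Y$ have modulus less than one, so $Y=0$.

(3) Choose unit vectors $a_0,\dots,a_{n+1}$ of which any $n+1$ are linearly independent. Around each pair $\pm a_j$ choose a pair of closed caps of radius $\epsilon_j$. We take the radii distinct, and so small that the caps are disjoint and cover less than half of $S^n$. On the $j$th pair of caps use a rotated copy of Lemma \ref{lem:twist}, with $Za_j=0$ and with $f$ a small radial bump function whose support is that pair of caps. The condition $\im D=0$ is local, so the sum $\phi$ of these deformations is special. It can be made arbitrarily small.

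Let $\psi$ be an isometry of $F_\phi$, and let $T$ be as in (1). Since $\det T=\pm1$, the map $\psi$ preserves the measure $\sigma$. By \eqref{eq:stokes} the total mass of $\sigma$ is $\vol(S^n)$. The open set $O=S^n\setminus\supp\phi$ lies in $M_\phi$ and carries more than half of this mass. So $\psi(O)$ meets $O$. Thus $T$ maps an open subset of $S^n$ to real vectors, and $T$ is real.

Comparing real and imaginary parts in $\iota\circ\psi=T\circ\iota$ now gives $\psi=T$ and $\phi\circ T=T\circ\phi$. Hence $T$ preserves each pair of caps, and every $a_j$ is an eigenvector of $T$. This forces $T=\pm I$. Conversely, $-I$ is an isometry, since it maps $\dot\gamma(0)$ to $\dot\gamma(\pi)$ for every unit speed geodesic.
\end{proof}

\subsection{Proofs of Theorem B and Corollary D}

Let $\kappa=-1$, and write $F_0$ for the hyperbolic norm. The metrics $F_\phi$ need not be reversible. We correct this using the fact that they differ from $F_0$ only on two disjoint and opposite sets of geodesics. Put
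\[
\mcU=\{(p,y)\in T\bbH^n\setminus0:(\R p+\R_+y)\cap\mcK\neq\emptyset\},
\]
and let $-\mcU$ be its image under $y\mapsto-y$.

\begin{lemma}\label{lem:U}
Let $\phi$ be a small deformation.
\begin{enumerate}
\item The sets $\mcU$ and $-\mcU$ are disjoint and closed in $T\bbH^n\setminus0$. Each tangent space contains a hyperplane that meets neither.
\item Outside $\mcU\cup-\mcU$ we have $F_\phi=F_0$. Each of $\mcU$ and $-\mcU$ is invariant under the geodesic flow of $F_\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in\bbH^n$ the line $\R p$ misses $\mcK$. Since $\mcK\cap S^n$ is compact, it follows that $\mcU$ is closed. If $\mcK$ met both half-planes $\R p\pm\R_+y$, then by convexity it would meet $\R p$. So $\mcU$ and $-\mcU$ are disjoint. The fibre $\mcU_p$ is the projection of $\mcK$ to $T_p\bbH^n$ along $p$. Hence $\mcU_p\cup\{0\}$ is a closed convex cone containing no line, and some linear form is positive on $\mcU_p$. This proves (1).

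If $(p,y)\notin\mcU\cup-\mcU$, then the plane spanned by $p$ and $y$ misses $\pm\mcK$. By Lemma \ref{lem:discs}(3) and (4), the curve $x$ attached to $(p,y)$ is a linear parametrisation of this plane. So $F_\phi(p,y)=F_0(p,y)$, and the geodesic \eqref{eq:geodesic} stays in the plane. Thus the complement of $\mcU\cup-\mcU$ is invariant. Orbits are connected, so by (1) each of $\mcU$ and $-\mcU$ is invariant.
\end{proof}

We may therefore define
\[
\wt F_\phi(p,y)=
\begin{cases}
F_\phi(p,y)&\text{if }(p,y)\notin-\mcU,\\
F_\phi(p,-y)&\text{if }(p,y)\notin\mcU .
\end{cases}
\]
The two open sets cover $T\bbH^n\setminus0$, and on their intersection both expressions equal $F_0$. So $\wt F_\phi$ is a smooth reversible Finsler metric.

\begin{proof}[Proof of Theorem B]
We take the metrics $\wt F_\phi$ for the special deformations $\phi=fZx$ of Lemma \ref{lem:twist}.

(1) By Proposition \ref{prop:curvature} and \eqref{eq:formula}, the metric $F_\phi$ satisfies $K=-1$ and $S_\sigma=0$, where $\sigma$ is the hyperbolic volume. So does the reverse metric $F_\phi(p,-y)$, whose geodesics, Jacobi fields and parallel frames are those of $F_\phi$ traversed backwards. Both equations are local on $T\bbH^n\setminus0$, so they hold for $\wt F_\phi$. By Lemma \ref{lem:volume}, $S=0$. The bounds on the fundamental tensor, and with them completeness, come from Proposition \ref{prop:convex}.

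Next we show that the parametrisation is injective. Suppose that $\wt F_\phi=\wt F_{\phi_1}$. Let $c\in\mcK\cap S^n$, and consider the great circle that runs from $e_0$ towards $c$. Its tangent vector at $e_0$ lies in $\mcU$. Let $x$ be the curve of Lemma \ref{lem:discs}, for $\phi$, that passes through the ray of $c$ in the direction of this circle. For small $\phi$ it is $C^1$-close to the circle, uniformly in $c$. So it yields a geodesic $\gamma(s)=x(u(s))$ of $F_\phi$ with a tangent vector outside the closed set $-\mcU$.

By Lemma \ref{lem:U}, $\dot\gamma$ never enters $-\mcU$. Outside $-\mcU$ we have $F_\phi=F_{\phi_1}$. Hence $\gamma$ is also a geodesic of $F_{\phi_1}$, and by \eqref{eq:geodesic}
\[
x(u(s))=x_1(g\,u(s))
\]
for some $g\in\GL^+(2,\R)$ and some curve $x_1$ belonging to $\phi_1$. Both deformations vanish on timelike vectors. So the admissible functions $\iota\circ x$ and $\iota_1\circ x_1\circ g$ agree on an open cone in $\R^2$, and therefore everywhere. Their real parts give $x=x_1\circ g$, and their imaginary parts then give $\phi(c)=\phi_1(c)$. Thus $\phi=\phi_1$. Finally, $\phi$ determines $f$, because $Zx\neq0$ on a dense set.

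(2) Let $\psi$ be an isometry from $\wt F_\phi$ to $\wt F_{\phi_1}$, and let $p\in\bbH^n$. Take hyperplanes at $p$ and at $\psi(p)$ as in Lemma \ref{lem:U}(1), and pull back the second by $d\psi$. Since $n\geq3$, the two hyperplanes in $T_p\bbH^n$ share a nonzero vector. Near this vector,
\[
F_0=\wt F_\phi=\psi^*\wt F_{\phi_1}=\psi^*F_0 .
\]
So the quadratic forms $g_0$ and $\psi^*g_0$ agree on an open subset of $T_p\bbH^n$, and hence everywhere.

(3) Let $\mu(p)$ be the spherical measure, with respect to $g_0$, of the open set of directions at $p$ in which $\wt F_\phi\neq F_0$. If $\wt F_\phi$ is Riemannian, then $\mu=0$, since $\wt F_\phi$ agrees with $F_0$ on an open subset of each tangent space.

If $\wt F_\phi$ is homogeneous, then $\mu$ is constant by (2). Consider the point $p=\cosh r\,e_0+\sinh r\,e_n$ and the unit tangent vector $\eta=\sinh r\,e_0+\cosh r\,e_n$. If $c\in\mcK$ has $c_n=1$, then its projection to $T_p\bbH^n$ has component $q(c,\eta)\geq\frac12\cosh r$ along $\eta$, while its component orthogonal to $\eta$ has length at most $\frac12$. So $\mcU_p$ shrinks to a ray as $r\to\infty$, and again $\mu=0$.

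In both cases $\wt F_\phi=F_0=\wt F_0$, and injectivity gives $\phi=0$.
\end{proof}

\begin{proof}[Proof of Corollary D]
Take any metric of Theorem B with nonzero parameter. By the Cartan--Hadamard theorem \cite[Section 9.4]{BCS}, each exponential map is a $C^1$ diffeomorphism. It carries the $F$-ball of radius $r$ onto the metric ball of radius $r$. By Lemma \ref{lem:volume}(2), the Busemann--Hausdorff volume of this ball is
\[
\vol(S^{n-1})\int_0^r\sinh^{n-1}s\,ds .
\]
For a reversible metric this volume is the Hausdorff measure \cite{Busemann}. The mean curvature of a geodesic sphere is the radial logarithmic derivative of the volume density \cite[Section 14.3]{ShenLectures}. By the same lemma it equals $(n-1)\coth r$.
\end{proof}

The last argument applies equally to the spheres of Theorem A, where the mean curvature is $(n-1)\cot r$. Hence there are also closed, simply connected harmonic Finsler manifolds with finite isometry group.

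\end{document}
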